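# Anomalous dissipation for the unforced Navier–Stokes equations from a fixed initial datum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, finite-energy initial velocity on $\mathbb R^2\times\mathbb T$ for which the three-dimensional Navier–Stokes equations, with no force, dissipate nearly all the energy by time $1$ along a sequence of viscosities tending to zero. The datum does not depend on the viscosity. Swarms of freely moving vortex dipoles produce a cascade of alternating shears.

## 1. Introduction

The zeroth law of turbulence asserts that the energy dissipated by solutions of
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0,\qquad u(0)=u_0\tag{1}$$
need not vanish as $\nu\to0$. Previous rigorous results are of three kinds.

* **Passive scalars in a prescribed flow.** Examples of anomalous dissipation are given in [1, 2], and for all smooth data by Armstrong–Vicol [3] and Elgindi–Liss [4]. Later work treats weak Euler flows [5], total dissipation [6] and the sharp Osgood threshold [7].
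* **Forced Navier–Stokes.** Bruè and De Lellis [8] obtained anomalous dissipation; see also [4, 9, 10, 11]. A body force, allowed to depend on $\nu$, sustains the cascade.
* **Unforced Navier–Stokes with data depending on $\nu$.** See [12, 13]. With such data even the heat equation can dissipate anomalously.

To my knowledge, no boundaryless example was known with zero force and a fixed datum, even a datum merely in $L^2$. We give one on $\mathbb R^2\times\mathbb T$, where $\mathbb T=\mathbb R/\mathbb Z$.

If $u_0=(v_0,\theta_0)\in L^2$ is independent of $x_3$, then (1) has the solution $u^\nu=(v,\theta)$, where $v$ solves the planar Navier–Stokes equations and
$$\partial_t\theta+v\cdot\nabla\theta=\nu\Delta\theta.\tag{2}$$
This solution is smooth for $t>0$ and satisfies the energy equality.

**Theorem.** *For every $\delta>0$ there are a nonzero divergence-free $u_0\in C^\infty\cap L^2(\mathbb R^2\times\mathbb T)$, independent of $x_3$, and a sequence $\nu_n\downarrow0$ such that*
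$$2\nu\int_0^1\|\nabla u^\nu\|_{2}^2\,dt\ \ge\ (1-\delta)\|u_0\|_{2}^2\qquad\text{for all }\nu\in\bigcup_n[\nu_n^2,\nu_n].$$
*Moreover $u_0\in H^{1/1000}$.*

**Remarks.**

1. No choice of solution is involved. By the argument of [14], $u^\nu$ is the only Leray–Hopf solution: Ladyzhenskaya's inequality on horizontal planes gives $|\int (w\cdot\nabla u^\nu)\cdot w|\le C\|\nabla u^\nu\|_2\|w\|_2\|\nabla w\|_2$.
2. For our $v_0$, the map $\theta_0\mapsto\limsup_n(\nu_n\int_0^1\|\nabla\theta\|_2^2)^{1/2}$ is a nonzero continuous seminorm on $L^2$. Hence anomalous dissipation occurs for an open dense set of vertical components.
3. The construction uses the unbounded domain, and $v_0$ is unbounded at infinity. I do not obtain the result on $\mathbb T^3$ or $\mathbb R^3$, or along the full limit $\nu\to0$.

**Idea of the proof.** A passing vortex dipole displaces the fluid along its path. This is Darwin's drift [15]; see [16] for its use in stirring. A swarm of $K/a$ nearly parallel dipoles of size $a$ therefore leaves behind a strong shear when $K$ is large. At speed $V$ its energy is about $KV^2a$, up to a logarithm, so it can be very fast and still have very little energy.

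We place infinitely many swarms far from the origin. They cross the unit disc one after another before time $1$, in alternating directions. This realizes the alternating shears of [1, 4] without a force. As in [4], the shear strengths grow, which makes the errors summable.

Each swarm is deflected by the others by much more than $a$, in a way that depends on $\nu$. We therefore choose its initial positions at random and show that one choice works for every possible deflection.

## 2. The initial velocity

### Parameters

Identify $\mathbb R^2$ with $\mathbb C$. Write $B_r$ for the disc of radius $r$ about $0$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\nabla^\perp=i\nabla$. The Biot–Savart kernel $\mathcal K(x)=i/(2\pi\bar x)$ satisfies
$$\|\mathcal K*f\|_\infty\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2}.\tag{3}$$

Two large absolute integers $P$ and $L$ are fixed in §5 and §6. Then $j_0$ is taken large in terms of $P,L,\delta$. Constants $c,C$, and those in $O(\cdot)$, are absolute. The one exception is that the exponent in $j^{O(1)}$ may depend on $L$.

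There is one swarm for each $j\ge j_0$. Its parameters, usually written without the index $j$, are
$$a=e^{-P^n}\ \text{ for }P^n\le j<P^{n+1},\qquad V=a^{-1/4},\qquad \sigma=a^{20},\qquad \epsilon=\sigma^6,$$
$$K=j^8,\quad R=K^L,\quad \phi=R^{-10},\quad M=\phi^{-4},\quad d=(a\phi M/K)^{1/2},\quad h=d/j.$$
Since $j/P\le\log(1/a)\le j$, any fixed power of $j$ is smaller than any fixed negative power of $a$. We use this without comment. Note also that
$$jMa^2d^{-4}\le\phi,\qquad jad^{-2}\le\phi.\tag{4}$$

Swarm $j$ has direction $\mathbf e_j=\exp\big(i(j\pi/2+1/j)\big)$. When discussing it, we rotate coordinates so that $\mathbf e_j=1$ and use the time $s=V(t-1+1/j)$. Let $s_0$ correspond to $t=0$. The *window* of the swarm is the time interval $|s|\le M^2$. Consecutive windows are separated by gaps of length $\asymp j^{-2}$ in $t$.

### The flight plan

For $\lambda=(\alpha,\beta)\in\Omega=[1,9]\times[0,\phi M]$ put
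$$\zeta^0_\lambda=\alpha(1+i\beta/M),\qquad z^0_\lambda(s)=i(\alpha-5)+(s-M\beta)\zeta_\lambda^0,\qquad w_\lambda(s)=1+|s/M-\beta|.$$
Let $r_{\lambda\mu}=|z^0_\lambda-z^0_\mu|$. We have $w_\lambda\le CM\langle s\rangle$ and $\langle s\rangle\le CM^2\min(w_\lambda,\langle z^0_\lambda\rangle)$.

**Lemma 1.** *For $\lambda\ne\mu$,*
$$r_{\lambda\mu}\ge c|\lambda-\mu|(w_\lambda+w_\mu),\qquad \int_{\mathbb R}r_{\lambda\mu}^{-2}\,ds\le\pi|\lambda-\mu|^{-2}.$$

*Proof.* Let $\mu=(\alpha',\beta')$ and $\tilde s=s/M-\beta$. Write $\Delta$ for the value at $\lambda$ minus the value at $\mu$. Then
$$\tfrac1M\operatorname{Re}\Delta z^0=\tilde s\Delta\alpha-\alpha'\Delta\beta,\qquad \operatorname{Im}\Delta z^0-\tfrac{\beta'}M\operatorname{Re}\Delta z^0=\Delta\alpha+\alpha\tilde s\Delta\beta .$$
This linear system has determinant $\alpha\tilde s^2+\alpha'$, so $|\lambda-\mu|w_\lambda\le Cr_{\lambda\mu}$. The first claim follows by symmetry.

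The integral equals $\pi/|\operatorname{Im}(\overline{\Delta\zeta^0}\Delta z^0)|$, and $\operatorname{Im}(\overline{\Delta\zeta^0}\Delta z^0)=(\Delta\alpha)^2+\alpha\alpha'(\Delta\beta)^2$. ∎

For each integer $0\le l<\lfloor\phi M/(jd)\rfloor$, the $l$-th *comb* is
$$\big\{\big(kh,\ (lj+(k\bmod j))d\big):k\in\mathbb Z,\ 1\le kh\le9\big\}.$$
The *labels* are the points of all the combs. There are $N\asymp K/a$ of them. They are $d$-separated and lie in a strip of width $8$, so
$$\sum_{\mu\ne\lambda}\big(|\lambda-\mu|^{-1}+|\lambda-\mu|^{-2}\big)\le Cjd^{-2}.\tag{5}$$

### The dipoles

The dipole with label $\lambda$ and state $(z_\lambda,\zeta_\lambda)$ consists of vortices of circulation $\pm\Gamma_\lambda$ at $z_\lambda\pm b_\lambda$, where
$$\Gamma_\lambda=4\pi aV|\zeta^0_\lambda|\asymp a^{3/4},\qquad b_\lambda=ia|\zeta^0_\lambda|/\bar\zeta_\lambda .$$
As a pair of point vortices it has self-induced velocity $V\zeta_\lambda$. It generates the field $Vu_\lambda$, where
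$$u_\lambda(x)=4ia|\zeta_\lambda^0|\,\bar b_\lambda\Big/\,\overline{(x-z_\lambda)^2-b_\lambda^2}.$$
The initial states are
$$z_\lambda(s_0)=z^0_\lambda(s_0)+i\xi_\lambda,\qquad\zeta_\lambda(s_0)=\zeta^0_\lambda.\tag{6}$$
The *offsets* $\xi\in[-2h,2h]^N$ are chosen in §4, independently of $\nu$.

Let $\rho^0$ be the uniform probability density on $B_\epsilon$, radially mollified at scale $\epsilon^3$. Let $\omega_{0,j}$ be the vorticity obtained by giving each vortex of swarm $j$ this profile, and set $v_{0,j}=\mathcal K*\omega_{0,j}$.

One dipole has energy at most $Ca^{3/2}\log(a/\epsilon)$. Two dipoles have interaction energy at most $Ca^{3/2}a^2|\lambda-\mu|^{-2}$. By (5), $\|v_{0,j}\|_2^2\le CjKa^{1/2}$. Hence
$$\|v_{0,j}\|_2\le j^{-2}a^{1/5},\qquad\|\omega_{0,j}\|_2\le a^{-120}.\tag{7}$$

Set $v_0=\sum_{j\ge j_0}v_{0,j}$. Then $\|v_0\|_2\le 1/j_0$, and $v_0\in H^{1/1000}$ by interpolation. The supports of the $\omega_{0,j}$ tend to infinity, so $v_0$ is smooth.

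## 3. Point dipoles in an unknown background

Fix $j$. A *background* is a vector field $U$ on $[0,1]\times\mathbb C$, Lipschitz in $t$, with
$$|\nabla^kU|+|\partial_t\nabla^kU|\le j^{140}\langle z\rangle^{-1-k},\qquad 0\le k\le41.\tag{8}$$
Put $E^\pm_\lambda=(U/V+\sum_{\mu\ne\lambda}u_\mu)(z_\lambda\pm b_\lambda)$. In the time $s$, the point-vortex equations in this background are
$$z_\lambda'=\zeta_\lambda+F_\lambda,\quad\zeta_\lambda'=G_\lambda,\qquad F_\lambda=\frac{E^+_\lambda+E^-_\lambda}2,\quad G_\lambda=-\frac{\zeta_\lambda}{2\bar b_\lambda}\,\overline{E^+_\lambda-E^-_\lambda}.\tag{9}$$
An *approximate solution* satisfies (6) exactly and (9) up to errors of size $a^{12}$. A configuration is *regular* at time $s$ if, for all $\lambda\neq\mu$,
$$|z_\lambda-z_\lambda^0|\le a^{1/10}\langle s\rangle,\quad|\zeta_\lambda-\zeta^0_\lambda|\le a^{1/10},\quad|(z_\lambda-z_\mu)-(z^0_\lambda-z^0_\mu)|\le\tfrac12r_{\lambda\mu}.\tag{10}$$
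These conditions are convex.

For every $\lambda\in\Omega$, let $(z^U_\lambda,\zeta^U_\lambda)$ solve (6) and (9) with zero offset and with the other dipoles omitted. Define
$$\|(z,\zeta)\|=\max_\lambda\sup_s\big(|z_\lambda|/w_\lambda+M|\zeta_\lambda|\big).$$

**Lemma 2.**

*(a) The deviation $e_\lambda=z^U_\lambda-z^0_\lambda$ satisfies $|e_\lambda|+|\partial_\lambda e_\lambda|\le a^{1/5}\langle s\rangle$ and $|e_\lambda'|+|\zeta_\lambda^U-\zeta_\lambda^0|\le a^{1/5}$.*

*(b) Every approximate solution satisfies (10) with the right sides halved, and*
$$\|(z-z^U,\zeta-\zeta^U)\|\le C(|\xi|_\infty+\phi d).$$
*In particular, exact solutions exist for $0\le t\le1$.*

*(c) Let $\Delta$ denote the difference between two approximate solutions. Suppose their backgrounds satisfy $|\nabla^k(U-\tilde U)|\le\gamma\langle z\rangle^{-1-k}$ for $k\le1$ and $|z|\le20V$. Then*
$$\|(\Delta z-i\Delta\xi,\Delta\zeta)\|\le C\phi|\Delta\xi|_\infty+j^{O(1)}\gamma/V+a^{10}.$$
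*For exact solutions the last term is absent.*

*Proof.* On regular configurations we have the following bounds.

* The background contributes at most $j^{O(1)}V^{-1}\langle s\rangle^{-1}$ to $F_\lambda$ and $j^{O(1)}V^{-1}\langle s\rangle^{-2}$ to $G_\lambda$.
* Dipole $\mu$ contributes at most $Ca^2r_{\lambda\mu}^{-2}$ to $F_\lambda$ and $Ca^2r_{\lambda\mu}^{-3}$ to $G_\lambda$.

A derivative in $\zeta$ or $|\zeta^0|$ preserves these bounds. A derivative in $z$ gains a factor $\langle s\rangle^{-1}$ in the first case and $r_{\lambda\mu}^{-1}$ in the second. The integral form of (9) is
$$z_\lambda-z^0_\lambda=i\xi_\lambda+\int_{s_0}^s\big(F_\lambda+(s-s')G_\lambda\big)ds',\qquad\zeta_\lambda-\zeta^0_\lambda=\int_{s_0}^sG_\lambda\, ds'.\tag{11}$$

(a) The bounds without $\partial_\lambda$ follow from (11), since $|s-s'|\le2\langle s\rangle\langle s'\rangle$ and $\int_{-V}^V\langle s\rangle^{-1}ds\le Cj$. Let $H=\sup_s(|\partial_\lambda e_\lambda|/\langle s\rangle+|\partial_\lambda(\zeta^U_\lambda-\zeta_\lambda^0)|)$. Since $|\partial_\lambda z_\lambda^0|\le CM^2\langle s\rangle$, differentiating (11) gives $H\le j^{O(1)}V^{-1}(M^2+H)$. This proves (a).

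By Lemma 1 it follows that $|e_\lambda-e_\mu|\le a^{1/6}r_{\lambda\mu}$. Thus $(z^U,\zeta^U)$ is regular.

(b), (c) Since $|s-s'|\le Mw_\lambda(s)w_\lambda(s')$, the integral terms in (11) have norm at most
$$[F,G]:=\max_\lambda\int\big(|F_\lambda|+2Mw_\lambda|G_\lambda|\big)ds .$$
On regular paths, the background terms are Lipschitz from $\|\cdot\|$ to $[\cdot]$ with constant $j^{O(1)}/V$. By Lemma 1, (4) and (5), the interaction terms have size at most
$$CMa^2d^{-1}\max_\lambda\sum_{\mu\neq\lambda}\int r_{\lambda\mu}^{-2}\,ds\le CjMa^2d^{-3}\le C\phi d .$$
Since $(w_\lambda+w_\mu)/r_{\lambda\mu}\le C/d$, the same computation shows that their Lipschitz constant is at most $C\phi$. The errors in (9) contribute at most $a^{11}$. A change of background contributes $j^{O(1)}\gamma/V$.

Subtracting two copies of (11) now gives the estimates in (b) and (c) as long as the solutions are regular. The bound in (b) is at most $Cd/j$. With (a) and Lemma 1 this gives (10) with halved right sides. Regularity therefore persists by continuity. ∎

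## 4. Choosing the offsets

### The drift of one dipole

The unit dipole generates the field
$$u_*(p)=4/\overline{(p^2+1)}=\partial_2\psi-i\partial_1\psi,\qquad\psi(p)=2\log\frac{|p+i|}{|p-i|}.$$
In the frame of the dipole, particles obey $\dot p=u_*(p)-1$, which conserves $\operatorname{Im}p-\psi(p)$. The real axis is invariant. The only stagnation points are the nondegenerate saddles $\pm\sqrt3$, where the conserved quantity is $0$.

For $\eta\ne0$ let $p_\eta$ be the orbit arriving from $\operatorname{Re}p=+\infty$ at height $\eta$. It stays at distance at least $1/2$ from $\pm i$, because $|\psi|\ge2\log3>|\operatorname{Im}p|$ in those discs. It leaves towards $\operatorname{Re}p=-\infty$ at height $\eta$. It spends time $O(\log(2+1/|\eta|))$ near the saddles, so
$$\int\langle p_\eta\rangle^{-k}d\tau\le C\langle\eta\rangle^{1-k}\log(2+1/|\eta|),\qquad k=2,3,4.\tag{12}$$

Define the drift $D(\eta)=\int\operatorname{Re}u_*(p_\eta)\,d\tau$. A complete passage acts on the fluid by $(x,y)\mapsto(x+D(y),y)$. Hence the linearized flow along the whole orbit is $S(D'(\eta))$, where
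$$S(m)=\begin{pmatrix}1&m\\0&1\end{pmatrix}.$$
Gronwall's inequality and (12), applied to the first two variational equations, give
$$|D'(\eta)|+|D''(\eta)|\le C\big(|\eta|^{-2}+|\eta|^{-C}\big).\tag{13}$$
As $\eta\to0$ the time spent near the saddles diverges, so $D(\eta)\to\infty$. Consequently $|D'|\ge2$ on some interval $I_0\subset(0,1)$.

Given $Y\in\mathbb R^N$ and $y\in[-1,1]$, put $\eta_\lambda=(y-Y_\lambda)/a$. Call $y$ *good for $Y$* if
$$\#\{\lambda:|\eta_\lambda|\le r\}\le K^2r\quad\text{for all }r>0,\tag{14}$$
$$\Big|\sum_{|\eta_\lambda|\le R}D'(\eta_\lambda)\Big|\ge j^2.\tag{15}$$
Note that (14) forces $|\eta_\lambda|\ge K^{-2}$ for every $\lambda$.

### Lanes

On the window, let $\Theta_s$ be the flow of $U/V$ with $\Theta_{-M^2}=\mathrm{id}$. Then $\Theta^{\pm1}-\mathrm{id}$ has $C^1$ norm at most $a^{1/5}$ in $(s,z)$.

For an approximate solution put $\tilde e_\lambda=\Theta_s^{-1}(z_\lambda)-z^0_\lambda$. By (9) and (10), $|\tilde e_\lambda|+|\tilde e_\lambda'|\le a^{1/12}$ on the window. So for each $x\in[-1,1]$ there are unique $s_\lambda$ and $Y_\lambda$ with
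$$z_\lambda(s_\lambda)=\Theta_{s_\lambda}(x+iY_\lambda).$$
We call $Y=(Y_\lambda)$ the *lanes* at $x$. They satisfy $|s_\lambda-M\beta|\le2$ and
$$Y_\lambda=\alpha-5+\tfrac\beta Mx+\big(\operatorname{Im}\tilde e_\lambda-\tfrac\beta M\operatorname{Re}\tilde e_\lambda\big)(s_\lambda).\tag{16}$$

Suppose $x$ changes by $O(E)$ and $\tilde e_\lambda$ changes by $i\Delta\xi_\lambda+O(E)$ on $|s-M\beta|\le2$. Then $s_\lambda$ changes by $O(E)$, so
$$\Delta Y_\lambda=\Delta\xi_\lambda+O(E).\tag{17}$$
On this interval $w_\lambda\le2$, so Lemma 2 supplies such bounds.

**Proposition 3.** *There are offsets $\xi$ with the following property. For every background, every approximate solution on $0\le t\le1$ with these offsets, and every $x\in[-1,1]$, there is $\tilde Y$ with $|\tilde Y-Y|_\infty\le\phi a$ and*
$$\big|\{y\in[-1,1]:y\text{ is not good for }\tilde Y\}\big|\le Cj^{-2}.$$
*One can take $\tilde Y$ piecewise constant in $x$.*

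*Proof.* For any $Y$, the weak maximal inequality for the measure $\sum_\lambda\delta_{Y_\lambda}$ shows that (14) fails on a set of measure at most $CNa/K^2\le C/K$. It remains to control the measure $f(Y)$ of the set where (15) fails.

Fix $U$ and $x$. Take $\xi$ uniformly distributed in $[-2h,2h]^N$, and let $Y(\xi)$ be the lanes of the exact solution.

*Comparison with independent lanes.* By Lemma 2(c) and (17), the map $\xi\mapsto Y(\xi)-\xi$ is $C\phi$-Lipschitz in the maximum norm. So $\xi\mapsto Y(\xi)$ is injective and has Jacobian at least $(1-C\phi)^N$. Its image lies in the cube with centre $Y(0)$ and half-side $2h(1+C\phi)$. Let $\mathbb Q$ be the uniform probability on that cube. The law of $Y(\xi)$ is then at most $e^{C\phi N}\mathbb Q$.

*The mean of $f$.* By (16) and Lemma 2(a), the lanes of $z^U$ have the form $\alpha-5+g(\lambda)$, with $|g|\le2\phi$ and $\operatorname{Lip}g\le2/M$. By Lemma 2(b), $Y_\lambda(0)$ differs from this by $O(\phi d)$. Consecutive labels of a comb are at distance at most $2j^2h$. Their lanes $Y_\lambda(0)$ therefore differ by $h(1+O(j^2/M+j\phi))$.

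Fix $y\in[-1,1]$. Every comb then contains a label with $|Y_\lambda(0)-y|\le h$. Under $\mathbb Q$ the variables $X_\lambda=D'(\eta_\lambda)1_{|\eta_\lambda|\le R}$ are independent. For the labels just selected, $X_\lambda=0$ with probability at least $1/2$. Using $I_0$, also $|X_\lambda|\ge2$ with probability at least $ca/h$.

Put $\mathcal Q(X)=\sup_m\Pr(X\in[m,m+1])$. The Kolmogorov–Rogozin inequality [17] for independent variables states that
$$\mathcal Q\Big(\sum X_\lambda\Big)\le C\Big(\sum\big(1-\mathcal Q(X_\lambda)\big)\Big)^{-1/2}.$$
The last sum is at least $c\,\frac{\phi M}{jd}\cdot\frac ah=cK$. So (15) fails with probability at most $Cj^2K^{-1/2}$. Hence $\mathbb E_{\mathbb Q}f\le Cj^{-2}$.

*Concentration.* Changing one $Y_\lambda$ changes $f$ by at most $4Ra$. McDiarmid's inequality [18] gives
$$\mathbb Q\big(f>\mathbb E_{\mathbb Q}f+j^{-2}\big)\le\exp\Big(-\frac{2j^{-4}}{N(4Ra)^2}\Big)\le e^{-cN/R^5}.$$
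Since $\phi=R^{-10}$, we conclude that $f(Y(\xi))\le Cj^{-2}$ except with probability at most $\exp(-a^{-0.99})$.

*Union bound.* The unit ball of $C^{41}$ on a fixed disc or annulus has a $\gamma$-net in $C^1$ of log-cardinality at most $C\gamma^{-1/20}\log(2/\gamma)$. To see this, round Taylor polynomials on a grid of mesh $c\gamma^{1/40}$.

Take $\gamma=a^{7/8}$. Apply this fact, after rescaling, on the $O(j)$ dyadic pieces of $B_{20V}$ and on a time grid of mesh $\gamma j^{-141}$. We obtain a $\gamma$-net of backgrounds, in the sense of Lemma 2(c), of log-cardinality at most $j^{O(1)}\gamma^{-21/20}\le a^{-0.95}$. Take also an $a^2$-net for $x$.

By the union bound, some $\xi$ satisfies $f(Y(\xi))\le Cj^{-2}$ at all net points simultaneously. For general $(U,x)$, let $\tilde Y$ be the lanes at a nearest net point. The flow $\Theta^{-1}$ changes by at most $CM^2\gamma/V$ on $B_{10}$. Lemma 2(c) and (17) then give $|\tilde Y-Y|_\infty\le j^{O(1)}a^{9/8}\le\phi a$. ∎

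We fix these offsets for every $j$. This completes the definition of $v_0$.

## 5. The viscous solution follows the point dipoles

Let $n$ be large, $\nu_n=e^{-1000P^n}$ and $\nu\in[\nu_n^2,\nu_n]$. Call swarm $j$ *active* if $j<P^{n+1}$. For active swarms $\nu\le a^{1000}$.

**Proposition 4.** *There is $t_0\in(0,\nu]$ such that the following holds after replacing $v(t)$ by $v(t+t_0)$.*

*(i) For each active swarm there are a background $U$ and an approximate solution with the following property. During the window, $v-U-V\sum_\lambda u_\lambda$ and its first two spatial derivatives are bounded by $a^{15}$ at all points of $B_3$ at distance at least $a/20$ from the points $z_\lambda\pm b_\lambda$.*

*(ii) At times $t\in[\nu,1]$ outside the active windows, $\|v\|_{C^2(B_3)}\le C/j_0$.*

The proof combines an energy argument with an iteration on the escaped mass. These are established techniques for vortex confinement; see [19, 20], and [21] for a single viscous dipole. We prove the version we need.

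For a probability density $\rho\le1/(\pi\epsilon^2)$ with finite second moment, set
$$\mathcal D(\rho)=\tfrac14+\iint\log\frac{|x-y|}\epsilon\,\rho(x)\rho(y)\,dx\,dy.$$
This vanishes for the uniform density on $B_\epsilon$. Hence $\mathcal D(\rho^0)\le C\epsilon^2$.

**Lemma 5.** *If $\mathcal D(\rho)\le1$, some disc of radius $C\epsilon$ contains all but $C\mathcal D(\rho)$ of the mass.*

*Proof.* Scale to $\epsilon=1$. The negative part of the logarithm has a bounded potential against $\rho$. So there is $x_*$ with $\int\log_+|x-x_*|\,\rho\le C$. For a large constant $r$, at least half the mass lies in $B(x_*,r/2)$.

Write $\rho=\rho_1+\rho_2$, where $\rho_2$ is the part outside $B(x_*,r)$, of mass $m\le1/2$. By the Riesz rearrangement inequality, $\iint\log|x-y|\rho_1\rho_1$ is at least its value for a disc of density $1/\pi$ and the same mass. That value is at least $-\frac14-Cm$. On the support of $\rho_2$, the potential of $2\rho_1+\rho_2$ is at least $\log(r/2)-C$. Hence $\mathcal D\ge m(\log(r/2)-C)\ge m$. ∎

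*Proof of Proposition 4.* We use the standard planar bounds
$$\|v(t)\|_2\le\|v_0\|_2\le1,\qquad\|\nabla^kv(t)\|_\infty\le C_k(\nu t)^{-C_k}\quad(0<t\le2).\tag{18}$$
The second follows from $\|\omega(t)\|_2^2\le(2\nu t)^{-1}$, Nash's estimate and parabolic smoothing. Let $A\ge100$ be an absolute constant, to be fixed in Step 6.

**Step 1: the inactive swarms.** Let $v^{\rm ac}$ be the solution whose initial vorticity $\omega_0^{\rm ac}$ consists of the active swarms only. The $L^1$ and $C^2$ norms of $\omega^{\rm ac}_0$ are at most $\nu^{-1}$. Hence $\|v^{\rm ac}\|_\infty\le C\nu^{-1}$, and the energy estimate gives
$$\tfrac d{dt}\|v-v^{\rm ac}\|_2^2\le C\nu^{-3}\|v-v^{\rm ac}\|^2_2 .$$
By (7), the initial difference is at most $\nu^{P/10^4}$ in $L^2$. At time $t_0=\nu^{A+3}$ it is at most twice that.

Interpolate with (18), and fix $P$ large in terms of $A$. This gives $\|(\omega-\omega^{\rm ac})(t_0)\|_\infty\le\nu^{A+1}$. The maximum principle gives $\|\omega^{\rm ac}(t_0)-\omega_0^{\rm ac}\|_\infty\le Ct_0\nu^{-2}$.

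Shift time by $t_0$. We can now write
$$\omega=\sum_\iota\Gamma_\iota\rho_\iota+\tilde\omega,\qquad\|\tilde\omega\|_\infty\le\nu^A.$$
Here $\iota$ runs over the active vortices, with signed circulations $\Gamma_\iota$. Each $\rho_\iota$ solves (2) and starts from the prescribed translate of $\rho^0$. In particular $\rho_\iota\le1/(\pi\epsilon^2)$.

The field $\tilde v=v-\sum\Gamma_\iota\mathcal K*\rho_\iota$ is divergence-free with curl $\tilde\omega$. The subtracted sum has $L^4$ norm at most $C\nu^{-1}$. Comparing $\tilde v$ with its averages over discs of radius $r$ gives
$$\|\tilde v\|_\infty\le C\big(r\nu^A+r^{-1}+r^{-1/2}\nu^{-1}\big).$$
Taking $r=\nu^{-A/2}$ gives $\|\tilde v\|_\infty\le\nu^{A/5}$. In particular $\|v\|_\infty\le C\nu^{-1}$.

**Step 2: the bootstrap.** Let $X_\iota=\int x\rho_\iota$. Define the dipole states by requiring the points $z_\lambda\pm b_\lambda$ to be these centres.

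Let $\mathsf n$ be $\sqrt{2\nu}$ times a planar Brownian motion. Then $\rho_\iota(t)$ is the law of $x(t)+\mathsf n(t)$, where $x(0)$ has law $\rho_\iota(0)$ and
$$\dot x=v(t,x+\mathsf n(t)).\tag{19}$$
Call a continuous path $\mathsf n$ *tame* if $\sup_{[0,1]}|\mathsf n|\le\nu^{1/3}$. Tameness fails with probability at most $Ce^{-c\nu^{-1/3}}$.

Assume the following on $[0,t_*]$, where $t_*\le1$.

* **(H1)** For tame $\mathsf n$, solutions of (19) starting in $\operatorname{supp}\rho_\iota(0)$ satisfy $|x-X_\iota|\le\sigma/2$.
* **(H2)** Every active swarm is regular.

Both hold strictly at $t=0$. We will improve both, so by continuity they hold on $[0,1]$.

By (H1) and Gaussian tail bounds, the mass and second moment of $\rho_\iota$ outside $B(X_\iota,\sigma)$ are smaller than any fixed power of $\nu$. Let $v_\iota$ be the velocity generated by $\Gamma_\iota\rho_\iota1_{B(X_\iota,\sigma)}$. By (3),
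$$v=\sum_\iota v_\iota+v_{\rm err},\qquad\|v_{\rm err}\|_\infty\le2\nu^{A/5}.\tag{20}$$

Next we separate the swarms. By (H2), a centre $X$ of swarm $j$ lies within $6+2\phi_j|X|$ of the line $\mathbb R\mathbf e_j$. Outside its window it satisfies $|X|\ge|s|/2\ge M^2/2$.

Let $X'$ be a centre of swarm $j'\ne j$, and let $k=\min(j,j')$. The two lines meet at an angle at least $ck^{-2}$. The midpoints of the two windows are at least $ck^{-2}$ apart in $t$. Thus $\max(|X|,|X'|)\ge cV_kk^{-2}$, and
$$|X-X'|\ge ck^{-2}\max(|X|,|X'|)\ge3j^{-3}\langle X\rangle+1.\tag{21}$$
Within a swarm, centres are at least $a$ apart.

**Step 3: the second moment.** Let $\kappa$ be a smooth radial probability density supported in $\{1/4\le|x|\le1/2\}$, and put $\kappa_\ell=\ell^{-2}\kappa(\cdot/\ell)$. Then $\kappa_\ell*\mathcal K$ vanishes on $B_{\ell/4}$ and equals $\mathcal K$ outside $B_{\ell/2}$. Moreover
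$$|\nabla^k\kappa_\ell*v|\le C_k\ell^{-1-k},\qquad|\partial_t\nabla^k\kappa_\ell*v|\le C_k\ell^{-3-k}.\tag{22}$$
These follow by scaling from $\|v\|_2\le1$ and $\partial_tv=-\mathbb P\operatorname{div}(v\otimes v)+\nu\Delta v$, where $\mathbb P$ is the Leray projector.

Fix one vortex and drop $\iota$. Put $\bar v=\kappa_a*v$. By (20) and the separation of the centres,
$$v=\Gamma\mathcal K*\rho+\bar v+O(\nu)\quad\text{on }B(X,a/8).$$
Use the coordinate $y=x-X$, and let $I=\int|y|^2\rho\le2\sigma^2$. Since $\mathcal K$ is odd, $\dot X=\bar v(X)+O(a^{-3}I+\nu)$.

Define $\Psi$ by $\nabla^\perp\Psi=\bar v(X+y)-\bar v(X)$ and $\Psi(t,0)=0$. By (22),
$$|\nabla\Psi|\le Ca^{-1},\quad|\nabla^2\Psi|\le Ca^{-2},\quad|\Psi|\le Ca^{-2}|y|^2,\quad|\partial_t\Psi|\le Ca^{-4}|y|^2.$$
Let $g=\frac1{2\pi}\log|\cdot|*\rho$. On $B_{a/8}$ the velocity in the moving frame is
$$\nabla^\perp(\Gamma g+\Psi)+\big(\bar v(X)-\dot X\big)+O(\nu).\tag{23}$$

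The functional $\mathcal H=\frac\Gamma{4\pi}\mathcal D(\rho)+\int\Psi\rho$ has first variation $\Gamma g+\Psi$, up to a constant. So the first term of (23) does not change $\mathcal H$. Since $\int\rho\nabla g=0$, the second contributes $O(a^{-1}(a^{-3}I+\nu))$. The term $\int\rho\,\partial_t\Psi$ is $O(a^{-4}I)$. Diffusion, the last term of (23) and the tails contribute $O(\nu\epsilon^{-2})$. Thus
$$|\dot{\mathcal H}|\le Ca^{-4}I+\epsilon^3.$$

Let $\bar I=\sup_{[0,t_*]}I$. Since $a\le|\Gamma|\le1$, we obtain $\mathcal D(\rho)\le Ca^{-5}(\bar I+\epsilon^2)\ll1$. The disc given by Lemma 5 must meet $B(X,\sigma)$, and the centre of mass minimizes the second moment. Therefore $\bar I\le C\epsilon^2+C\sigma^2a^{-5}(\bar I+\epsilon^2)$, which gives
$$\bar I\le C\epsilon^2.\tag{24}$$

**Step 4: improving (H1).** For $0\le k\le6$ put
$$r_k=8^{k-8}\sigma,\qquad\rho_k=\rho1_{|y|\ge r_k},\qquad m_k=\sup_{[0,t_*]}\int\rho_k.$$
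By (24), $m_k\le C\epsilon^2\sigma^{-2}$.

On $r_0\le|y|\le\sigma$ define $\mathcal R=\log|y|+2\pi\Psi/\Gamma$. It satisfies
$$\big|\mathcal R-\log|y|\big|+|\partial_t\mathcal R|\le\sigma,\qquad|\nabla\mathcal R|\le C\sigma^{-1},\qquad|\nabla^2\mathcal R|\le C\sigma^{-2}.$$
For $2r_k\le|y|\le\sigma$, (24) gives $\mathcal K*(\rho-\rho_k)=\mathcal K+O(\epsilon\sigma^{-2})$. There the velocity (23) equals
$$\tfrac\Gamma{2\pi}\nabla^\perp\mathcal R+\Gamma\mathcal K*\rho_k+O(\sigma^4).\tag{25}$$

Let $f$ be a smooth cutoff that equals $0$ for $|y|\le2r_k$, equals $1$ for $|y|\ge r_{k+1}$, and is a function of $\mathcal R$ in between. Differentiate $\int f\rho$, which vanishes initially. The first term of (25) drops out. After symmetrization in the two variables, the second contributes at most $C\|\nabla^2f\|_\infty m_k^2$. All other terms contribute $O(\sigma m_k)$. Hence
$$m_{k+1}\le C(\sigma m_k+\sigma^{-2}m_k^2)\le C\sigma m_k.$$

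It follows that $m_6\le C\epsilon^2\sigma^4$. By (3), $\|\mathcal K*\rho_6\|_\infty\le C\sigma^2$. So for tame $\mathsf n$, a solution of (19) in the annulus $\sigma/16\le|y|\le\sigma/2$ satisfies $\dot y=\frac\Gamma{2\pi}\nabla^\perp\mathcal R+O(\sigma^2)$. Along it $|d\mathcal R/dt|\le C\sigma$. It therefore cannot travel from radius $\sigma/16$ to radius $\sigma/4$ in unit time. This improves (H1).

**Step 5: improving (H2).** Fix an active swarm $j$. Let $v^{\rm pt}=V\sum_\lambda u_\lambda$ and $\ell(z)=j^{-3}\langle z\rangle$, and define
$$U(t,z)=\big(\kappa_{\ell(z)}*(v-v^{\rm pt})\big)(t,z).$$
Each $z$-derivative of $\kappa_{\ell(z)}(z-\cdot)$ is $\ell^{-1}$ times a bump of the same scale. So (22) holds with $\ell=\ell(z)$. The contribution of $v^{\rm pt}$ to $\nabla^kU$ is at most $CNVa^2\ell^{-2-k}$. This gives the spatial bounds in (8), with room to spare.

Let $v^{\rm own}$ be the sum of the $v_\iota$ belonging to swarm $j$. Suppose $B(z,\ell(z))$ meets no disc $B(X_\iota,\sigma)$ of another swarm. By the mean value property, at $z$ we have
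$$v-v^{\rm pt}-U=\mathcal E-\kappa_{\ell(z)}*\mathcal E,\qquad\mathcal E=v^{\rm own}-v^{\rm pt}+v_{\rm err}.\tag{26}$$
By Step 2, this applies within distance $a$ of the centres of swarm $j$. It also applies on $B_3$ during its window.

At distance at least $a/20$ from $X_\iota$, the field $v_\iota$ differs from the corresponding point-vortex field by at most $C|\Gamma_\iota|\sigma a^{-4}$ in $C^2$. Summed over the swarm, these errors are much smaller than $a^{15}$.

In $\dot X_\iota=\int v\rho_\iota$ the self-induced term vanishes. So the centres solve the point-vortex equations in the field $U$ with errors $O(a^{15})$. They therefore solve (9) with errors at most $a^{12}$.

In particular $|\dot z_\lambda|\le CV$ and $|\dot b_\lambda|\le CaV$. The contribution of $v^{\rm pt}$ to $\partial_t\nabla^kU$ is thus at most $CNV^2a^2(\ell^{-2-k}+\ell^{-3-k})$. Since $NV^2a^2\le1$, (8) holds.

Extend $U$ to be constant in time after $t_*$. Lemma 2(b) now improves (H2), and the bootstrap closes.

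**Step 6: conclusion.** For $t\ge\nu$, (18) bounds the $C^3$ norm of $v_{\rm err}$ by $\nu^{-C}$ at distance at least $\nu$ from the discs $B(X_\iota,\sigma)$. This exponent does not depend on $A$. Interpolate with (20) and fix $A$ large. Then $v_{\rm err}$ and its first two derivatives are at most $\nu$ at distance at least $2\nu$ from these discs. With (26) and the $C^2$ bound following it, this proves (i).

Outside the windows, $\sum v_\iota$ is harmonic in $B_9$ and has $L^2(B_9)$ norm at most $C/j_0$. This proves (ii). ∎

## 6. Each swarm acts as a strong shear

**Proposition 6.** *For each active swarm there is a set $\mathcal G_j\subset B_1$ with $|B_1\setminus\mathcal G_j|\le Cj^{-2}$ and the following property. Let $\mathsf n$ be tame, and consider a solution of (19) that lies in $\mathcal G_j$ at the start of the window.*

1. *During the window it moves by at most $a^{1/6}$ and stays at least $a/4$ from the vortex centres.*
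2. *Along it, the derivative of the flow between any two times of the window has norm at most $K^C$.*
3. *The derivative across the whole window is $S(\Sigma)+O(1)$ for some $\Sigma$ with $|\Sigma|\ge j^2$.*

*Proof.* Apply Proposition 3 to the background and approximate solution of Proposition 4. Let $\mathcal G_j$ be the set of $x_0+iy_0\in B_1$ such that $y_0$ is good for $\tilde Y(x_0)$. Fix such a point, with its numbers $\eta_\lambda$.

Put $o(s)=\Theta_s(x_0+iy_0)$ and rescale:
$$\tau=s/a,\qquad q=(x-o)/a,\qquad Z_\lambda=(z_\lambda-o)/a,\qquad p_\lambda=q-Z_\lambda .$$
Let $\tau_\lambda=s_\lambda/a$. The definition of the lanes gives
$$\dot Z_\lambda=\alpha+O(\phi),\qquad Z_\lambda=\alpha(\tau-\tau_\lambda)-i\eta_\lambda+O\big(\phi(\langle\eta_\lambda\rangle+|\tau-\tau_\lambda|)\big).\tag{27}$$

We argue by continuity under the hypotheses
$$|p_\lambda\pm i|\ge\tfrac13\ \text{ for all }\lambda,\qquad\int\sum_\lambda\langle p_\lambda\rangle^{-2}d\tau\le K^3.\tag{28}$$
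The window has length $2M^2/a$ in $\tau$, and the background contributes $O(j^{140}a|q|/V)$ to $\dot q$. Proposition 4(i) therefore gives $|q|\le CK^3$ and
$$\dot q=\sum_\lambda\Big(\alpha u_*(p_\lambda)+O(\phi\langle p_\lambda\rangle^{-2})\Big)+O(a^{6/5}).\tag{29}$$
The matrix of the linearized equation has the same form, with $\nabla u_*$ and $\langle p_\lambda\rangle^{-3}$ in place of $u_*$ and $\langle p_\lambda\rangle^{-2}$.

If $\lambda$ is the nearest dipole, then $|p_\mu|\ge c|\lambda-\mu|/a$ for $\mu\ne\lambda$. By (4) and (5),
$$\sum_{\mu\ne\lambda}|p_\mu|^{-1}\le C\phi.\tag{30}$$

*An almost conserved height.* Differentiate $\mathcal Y=\operatorname{Im}q-\sum_\lambda\psi(p_\lambda)$. The terms $\alpha\partial_1\psi(p_\lambda)$ coming from $\dot Z_\lambda$ cancel the main part of $\operatorname{Im}\dot q$. In $\sum_\lambda\nabla\psi(p_\lambda)\cdot\dot q$, the main diagonal terms vanish because $\nabla\psi\cdot u_*=0$. The off-diagonal terms are controlled by (30). Thus
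$$|\dot{\mathcal Y}|\le C\phi\sum_\lambda\langle p_\lambda\rangle^{-2}+Ca^{6/5}.$$
Initially $\mathcal Y=O(\phi)$. Hence $\mathcal Y=O(\phi K^3)$ throughout.

*Encounters.* Call $\lambda$ *near* if $|\eta_\lambda|\le R$. By (14) there are at most $K^2R$ near labels. For near $\lambda$ put $I_\lambda=\{|\tau-\tau_\lambda|\le R^2\}$, and otherwise put $I_\lambda=\emptyset$. These intervals are disjoint, because $|Z_\lambda-Z_\mu|\ge cd/a$. Taking $L\ge4$, we get from (27)
$$|p_\lambda|\asymp|\eta_\lambda|+|\tau-\tau_\lambda|\ge R\qquad\text{outside }I_\lambda.\tag{31}$$

Let $\lambda$ be near. At the start of $I_\lambda$ we have $\operatorname{Re}p_\lambda\ge R^2/2$. By (27), (30) and the bound on $\mathcal Y$, at that time
$$\eta':=\operatorname{Im}p_\lambda-\psi(p_\lambda)=\eta_\lambda+O(\phi R^2).$$
In particular $|\eta'|\ge K^{-2}/2$.

On $I_\lambda$ we have $\dot p_\lambda=\alpha(u_*(p_\lambda)-1)+O(\phi)$, and the linearized equation has matrix $\alpha\nabla u_*(p_\lambda)+O(\phi)$. Compare with the orbit $p_{\eta'}$ through the same starting point, run at speed $\alpha$. By (12), the Gronwall factor is at most $K^C$. The two paths therefore differ by at most $K^C\phi R^2$.

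For large $L$ this improves the first hypothesis in (28). By (12), (31), (14) and $|\eta_\lambda|\le C/a$,
$$\int\sum_\lambda\langle p_\lambda\rangle^{-2}d\tau\le C\log K\sum_\lambda\langle\eta_\lambda\rangle^{-1}\le CjK^2\log K\le K^3/2 .$$
This improves the second hypothesis. So (28) holds on the whole window, and assertion 1 follows.

*The derivative.* At the end of $I_\lambda$ we have $\operatorname{Re}p_\lambda\le-R^2/2$. The parts of the orbit $p_{\eta'}$ outside $I_\lambda$ thus contribute $O(R^{-4})$ to $\int|\nabla u_*|$. By Gronwall's inequality and (13), the propagator across $I_\lambda$ is
$$S(D'(\eta_\lambda))+O(K^CR^{-4}).$$
Propagators within $I_\lambda$ have norm at most $K^C$. Outside the encounters, the norm of the linearized matrix has total integral at most
$$C\Big(K^2R\cdot R^{-4}+\sum_{|\eta_\lambda|>R}\eta_\lambda^{-2}+a^{1/10}\Big)\le CK^2/R .$$

The full propagator is therefore a product of factors $S(c_k)+E_k$ with $\sum\|E_k\|\le K^C/R$. By (13) and (14), $\sum|c_k|\le K^C$. Since $S(c)S(c')=S(c+c')$, every product of consecutive matrices $S(c_k)$ has norm at most $K^C$. Expanding in the $E_k$ shows that the propagator equals
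$$S\Big(\sum_{|\eta_\lambda|\le R}D'(\eta_\lambda)\Big)+O(K^C/R).$$
Partial products are estimated in the same way, and all propagators have determinant one. The exponents $C$ do not depend on $L$, and we fix $L$ larger than all of them. With (15), this proves assertions 2 and 3. ∎

## 7. Proof of the Theorem

Fix a nonzero $\chi\in C_c^\infty(B_{1/2})$ and set
$$r_*=\tfrac12\inf_{j\ge j_0}e^{-10j}\prod_{k=j_0}^jk^2>0,\qquad\theta_0(x)=\chi(x)\sin\Big(\frac{j_0}{r_*}\,\mathbf e_{j_0}\cdot x\Big).$$
Let $u_0=(v_0,\theta_0)$. It is independent of $\nu$ and has the stated regularity. Also $c\le\|\theta_0\|_2\le C$.

Take $\nu$ as in §5 and use the shifted time. Let $t_j$ be the start of window $j$, and put $J=P^n$. Fix a time $t$ in the gap following window $J$.

Fix a tame path $\mathsf n$, and consider the area-preserving flow of (19) from time $\nu$ to time $t$. Let $\mathcal A$ be its inverse. Let $\Phi_j$ be the flow from $t_j$ to $t_{j+1}$, or to $t$ when $j=J$.

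**Good trajectories.** Call a trajectory starting in $B_{1/2}$ *good* if $x(t_j)\in\mathcal G_j$ for $j_0\le j\le J$. Up to its first failure, a trajectory moves by at most $C/j_0+\sum_j a_j^{1/6}<1/4$, so it stays in $B_1$. Hence the starting points that are not good have measure at most $C\sum_{j\ge j_0} j^{-2}\le C/j_0$.

Fix a good trajectory. We have $i\mathbf e_j=\mathbf e_{j+1}+O(j^{-2})$. Propositions 6 and 4(ii) therefore give, along it,
$$D(\Phi_j^{-1})=-\Sigma_j\big(\mathbf e_j\otimes\mathbf e_{j+1}+O(j^{-2})\big),\qquad|\Sigma_j|\ge j^2.\tag{32}$$
During this step all propagators have norm at most $K^C$, and $|\nabla^2v|\le a^{-3}$ within $a/10$ of the trajectory. By Duhamel's formula, a trajectory ending within $a^{10}$ of ours stays within $K^Ca^{10}$ of it. Its propagator differs from ours by at most $K^Ca^7$. So (32) holds, with the same $\Sigma_j$, on the disc of radius $a_j^{10}$ about the endpoint of the step.

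The errors in (32) are summable. The product of the bracketed matrices from $k$ to $J$ is thus $\mathbf e_k\otimes\mathbf e_{J+1}+O(1/j_0)$.

Put $\Pi_j=\prod_{k=j_0}^j|\Sigma_k|$, and let $\mathcal B$ be the disc of radius $r_*/\Pi_J$ about $x(t)$. By backward induction on $j$, the preimage of $\mathcal B$ at the end of step $j$ lies within
$$2r_*/\Pi_j\le e^{-10j}\le a_j^{10}$$
of the trajectory. So (32) applies at every step. Using also Proposition 4(ii) on $[\nu,t_{j_0}]$, we obtain
$$D\mathcal A=\pm\Pi_J\big(\mathbf e_{j_0}\otimes\mathbf e_{J+1}+O(1/j_0)\big)\quad\text{on }\mathcal B.\tag{33}$$

**Mixing.** Let $f=\theta_0\circ\mathcal A$. Choose a dyadic square $Q\subset\mathcal B$ containing $x(t)$, of side $l\asymp r_*/(\sqrt{j_0}\,\Pi_J)$.

By (33), $\chi\circ\mathcal A$ is constant on $Q$ up to $O(j_0^{-1/2})$. Up to the same error, the phase of the sine is affine on $Q$, with gradient of size $\asymp\sqrt{j_0}/l$. So the mean of $f$ over $Q$ is $O(j_0^{-1/2})$. Since $\nu\ge e^{-2000J}$, for large $n$ we have
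$$l\le\big((j_0-1)!/J!\big)^2\le\nu .$$

Choose such a square for every good trajectory, and keep the maximal ones. They are disjoint and lie in $B_2$. They cover $\{f\ne0\}$ except for a set of measure at most $C/j_0$. The Poincaré inequality on each square gives
$$\Big|\int fg\Big|\le C\nu\|\nabla g\|_2+Cj_0^{-1/2}\|g\|_2\qquad\text{for all }g\in H^1(\mathbb R^2).\tag{34}$$

**Dissipation.** Let $\tilde\theta$ solve (2) with value $\theta_0$ at the shifted time $\nu$. Starting the Brownian motion at that time, we have
$$\int\tilde\theta(t)\,g=\mathbb E\int(\theta_0\circ\mathcal A)(x)\,g(x+\mathsf n(t))\,dx .$$
Take $g=\tilde\theta(t)$. Use (34) for tame paths and Cauchy–Schwarz for the others. This gives
$$\|\tilde\theta(t)\|_2^2\le C\nu\|\nabla\tilde\theta(t)\|_2+Cj_0^{-1/2}$$
for every $t$ in the gap. The gap has length at least $cJ^{-2}$, and $\nu\int\|\nabla\tilde\theta\|_2^2\,dt\le C$. So at some time in the gap the first term is at most $CJ\sqrt\nu$, which tends to zero as $n\to\infty$.

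Return to the original time. For the actual vertical velocity,
$$\Big|\frac d{dt}\int\theta\,\theta_0\Big|\le\|\theta_0\|_2\big(\|\nabla\theta_0\|_\infty+\|\Delta\theta_0\|_2\big),\qquad\|\theta\|_2\le\|\theta_0\|_2.$$
Hence $\|\theta(t_0+\nu)-\theta_0\|_2\to0$ as $\nu\to0$. Since (2) is an $L^2$ contraction, $\theta-\tilde\theta$ remains $o(1)$ afterwards.

The gap ends before the original time $1$, and energy is nonincreasing. Therefore, uniformly for $\nu\in[\nu_n^2,\nu_n]$,
$$\|u^\nu(1)\|_2^2\le\|v_0\|_2^2+Cj_0^{-1/2}+o(1)\qquad(n\to\infty).$$
Choose $j_0$ large and discard finitely many $n$. The right side is then at most $\delta\|u_0\|_2^2$, and the energy equality proves the Theorem. ∎

## References

1. T. Drivas, T. Elgindi, G. Iyer, I.-J. Jeong, *Anomalous dissipation in passive scalar transport*, Arch. Ration. Mech. Anal. 243 (2022).
2. M. Colombo, G. Crippa, M. Sorella, *Anomalous dissipation and lack of selection in the Obukhov–Corrsin theory of scalar turbulence*, Ann. PDE 9 (2023).
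3. S. Armstrong, V. Vicol, *Anomalous diffusion by fractal homogenization*, Ann. PDE 11 (2025).
4. T. Elgindi, K. Liss, *Norm growth, non-uniqueness, and anomalous dissipation in passive scalars*, Arch. Ration. Mech. Anal. 248 (2024).
5. J. Burczak, L. Székelyhidi Jr., B. Wu, *Anomalous dissipation and Euler flows*, arXiv:2310.02934.
6. E. Hess-Childs, K. Rowan, *A universal total anomalous dissipator*, arXiv:2501.18526.
7. K. Liss, K. Luan, C. Tan, *Sharpness of the Osgood threshold for anomalous dissipation and non-uniqueness in passive scalar transport*, arXiv:2611.24784.
8. E. Bruè, C. De Lellis, *Anomalous dissipation for the forced 3D Navier–Stokes equations*, Comm. Math. Phys. 400 (2023).
9. E. Bruè, M. Colombo, G. Crippa, C. De Lellis, M. Sorella, *Onsager critical solutions of the forced Navier–Stokes equations*, Commun. Pure Appl. Anal. (2024).
10. A. Cheskidov, Q. Peng, *Anomalous dissipation at Onsager-critical regularity*, arXiv:2512.24568.
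11. C. Li, *An annular spiral construction for anomalous dissipation in the forced Navier–Stokes equations*, arXiv:2611.29458.
12. I.-J. Jeong, T. Yoneda, *Vortex stretching and enhanced dissipation for the incompressible 3D Navier–Stokes equations*, arXiv:2001.02333.
13. J. Li, Y. Yu, W. Zhu, *Anomalous dissipation for the d-dimensional Navier–Stokes equations*, arXiv:2307.06812.
14. C. Bardos, M. Lopes Filho, D. Niu, H. Nussenzveig Lopes, E. Titi, *Stability of two-dimensional viscous incompressible flows under three-dimensional perturbations and inviscid symmetry breaking*, SIAM J. Math. Anal. 45 (2013).
15. C. Darwin, *Note on hydrodynamics*, Proc. Cambridge Philos. Soc. 49 (1953).
16. J.-L. Thiffeault, S. Childress, *Stirring by swimming bodies*, Phys. Lett. A 374 (2010).
17. B. Rogozin, *An estimate for concentration functions*, Theory Probab. Appl. 6 (1961).
18. C. McDiarmid, *On the method of bounded differences*, Surveys in Combinatorics (1989).
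19. C. Marchioro, M. Pulvirenti, *Vortices and localization in Euler flows*, Comm. Math. Phys. 154 (1993).
20. D. Meyer, *Long time confinement of multiple concentrated vortices*, arXiv:2506.01477.
21. M. Dolce, T. Gallay, *The long way of a viscous vortex dipole*, arXiv:2407.13562.
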